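\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aff}{Aff}
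\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\odd}{odd}

\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\title[Nilpotency of the abelianized Torelli commutator subgroup]{The abelianized commutator subgroup of the Torelli group is a nilpotent module in every genus at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cI$ be the Torelli group of a surface of genus $g\geqslant3$ with at most one boundary component. We show that every metabelian quotient of $\cI$ is nilpotent. This strengthens Pshenichnyi's theorem that $[\cI,\cI]^{\ab}$ is finitely generated for $g=3$. Moreover, the second derived subgroup of $\cI$ has finite index in the fourth term of the lower central series. The primes dividing this index are exactly $2$ and $3$ for $g=3$, and exactly $2$ for $g\geqslant4$.
\end{abstract}

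\maketitle
\thispagestyle{empty}

\section{Introduction and preliminaries}

Let $g\geqslant3$ and $b\in\{0,1\}$, and let $\Sigma_g^b$ denote the compact oriented surface of genus $g$ with $b$ boundary components; a superscript $0$ is dropped. The \emph{Torelli group} $\cI_g^b$ consists of the elements of the mapping class group $\Mod(\Sigma_g^b)$ that act trivially on $H\coloneqq H_1(\Sigma_g^b;\Z)$. The twists $T_x$ about separating curves generate the \emph{Johnson kernel} $\cK_g^b\subset\cI_g^b$. For a group $G$, we write $G'$ and $G''$ for the first two derived subgroups and $G=\gamma_1G\supset\gamma_2G\supset\cdots$ for the lower central series.

The commutator subgroup $(\cI_g^b)'$ is finitely generated for $g\geqslant4$, by work of Ershov and He \cite{EH} and of Church, Ershov, and Putman \cite{CEP}. In genus three, finite generation of the abelianization was proved by Gaifullin \cite{G} for $\cK_3^b$ and then by Pshenichnyi \cite[Theorem~A]{Ps} for $(\cI_3^b)'$.

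Both abelianizations are finitely generated modules over the group ring of $(\cI_g^b)^{\ab}$. Such a module is \emph{nilpotent} if a power of the augmentation ideal annihilates it. This is much stronger than being finitely generated as an abelian group. Dimca, Hain, and Papadima \cite[Theorem~A]{DHP} showed that $\cK_g^{\ab}\otimes\Q$ is nilpotent for $g\geqslant4$, and Ershov and He \cite[Corollary~1.5]{EH} obtained integral nilpotency of both modules for $g\geqslant12$. For $g\geqslant3$, Gaifullin \cite[Theorem~E]{G} proved nilpotency of $\cK_g^{\ab}$ with respect to a subgroup of finite index. He pointed out that nilpotency of $(\cK_g^b)^{\ab}$ itself was open for $3\leqslant g\leqslant11$; see \cite[\S1.4]{G}. Our first theorem covers the whole range.

\begin{maintheorem}\label{theorem:A}
For $g\geqslant3$ and $b\in\{0,1\}$, the group $\cI_g^b/(\cI_g^b)''$ is nilpotent. In particular, $[\cI_g^b,\cI_g^b]^{\ab}$ and $(\cK_g^b)^{\ab}$ are nilpotent modules, and hence finitely generated abelian groups.
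\end{maintheorem}

Every group satisfies $G''\subset\gamma_4G$, so the best conceivable form of Theorem~\ref{theorem:A} is the equality $(\cI_g^b)''=\gamma_4\cI_g^b$. It is suggested by the computation of $\cK_g^{\ab}\otimes\Q$ for $g\geqslant6$ in \cite{DHP} and in the work of Morita, Sakasai, and Suzuki \cite{MSS}. We determine exactly at which primes this equality holds.

\begin{maintheorem}\label{theorem:B}
For $g\geqslant3$ and $b\in\{0,1\}$, the group $\gamma_4\cI_g^b/(\cI_g^b)''$ is finite. The set of primes dividing its order is $\{2,3\}$ if $g=3$, and $\{2\}$ if $g\geqslant4$.
\end{maintheorem}

For the group studied in \cite{Ps}, this leads to the following description.

\begin{maintheorem}\label{theorem:C}
The group $[\cI_3^b,\cI_3^b]^{\ab}$ has rank $307$ for $b=0$ and rank $386$ for $b=1$. In both cases it contains elements of order $2$ and of order $3$.
\end{maintheorem}

By \eqref{eq:N} below, $(\cK_3^b)^{\ab}$ also contains elements of order $3$. For $g\geqslant6$, torsion in the abelianized Johnson kernel was found by Nozaki, Sato, and Suzuki \cite{NSS}; see also Faes and Massuyeau \cite{FaM}. Theorem~\ref{theorem:B} shows that $\cI_g^b/(\cI_g^b)''$ has class at most three modulo torsion, and class at least four. We do not determine its exact class or the order of the finite group in Theorem~\ref{theorem:B}.

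As in \cite{Ps}, we start from Johnson's work and from the generators of Brendle, Margalit, and Putman \cite{BMP}. The idea of treating these generators by means of disk-pushing subgroups also comes from \cite{Ps}. The finite generation theorems of \cite{EH,CEP,G,Ps} are not used.

\subsection{Johnson's results}\label{section:Johnson}

We write $x\cdot y$ for the intersection form on $H$. A subgroup $Y\subset H$ is \emph{unimodular} if this form is unimodular on $Y$, and a \emph{plane} is a unimodular subgroup of rank two. Put $\Omega_Y\coloneqq\sum a_i\wedge b_i$, where the sum is over a symplectic basis of $Y$, and $\Omega\coloneqq\Omega_H$. When a symplectic basis of $H$ is fixed, we put $W_i\coloneqq\langle a_i,b_i\rangle$ and $\Omega_i\coloneqq a_i\wedge b_i$. For a primitive $x\in Y$, the vectors $y\in Y$ with $x\cdot y=1$ span $Y$. Hence $\Lambda^2Y$ is spanned by the elements $\Omega_W$ for planes $W\subset Y$.

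A \emph{BP map} is a product $T_yT_z^{-1}$, where $y$ and $z$ are disjoint, nonisotopic, homologous nonseparating curves. We use the following theorems of Johnson \cite{J0,JQ,J1,J2,J3}.

\begin{enumerate}
\item The group $\cI_g^b$ is finitely generated.
\item The Johnson homomorphism $\tau$ maps $\cI_g^1$ onto $U_g^1\coloneqq\Lambda^3H$ and $\cI_g$ onto $U_g\coloneqq\Lambda^3H/(\Omega\wedge H)$. Its kernel is $\cK_g^b$, and $\cK_g^b/(\cI_g^b)'$ is a finite elementary abelian $2$-group.
\item Let $B_n$ be the space of Boolean polynomials of degree at most $n$ in symbols $\bar h$, $h\in H$, subject to $\overline{x+y}=\bar x+\bar y+x\cdot y$. The Birman--Craggs--Johnson homomorphism $\sigma$ identifies $H_1(\cI_g;\F_2)$ with a quotient of $B_3$.
\item If $x$ bounds a once-holed torus with symplectic basis $a_1,b_1$, then $\sigma(T_x)=\bar a_1\bar b_1$. If the curves of a BP map have homology class $h$ and bound a pair of pants together with $x$, then this map has $\tau=\pm\Omega_1\wedge h$ and $\sigma=\bar a_1\bar b_1(\bar h+1)$. If $x$ instead bounds a subsurface with homology $Y$, then $\tau=\pm\Omega_Y\wedge h$.
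\end{enumerate}

\subsection{Generators of the commutator subgroup}

A \emph{basic commutator} is an element $[T_x,T_yT_z^{-1}]$ in which $x$ is separating, $T_yT_z^{-1}$ is a BP map, $x$ meets each of $y$ and $z$ twice in minimal position, and each of $x\cup y$ and $x\cup z$ cuts the surface into two pieces.

\begin{theorem}[{\cite[Theorem~B]{BMP}}]\label{theorem:BMP}
Let $g\geqslant3$ and $b\in\{0,1\}$. The following elements generate $(\cI_g^b)'$: the squares $T_x^2$ with $x$ separating, the basic commutators, and the products $T_xT_yT_z$ over the three boundary curves of a pair of pants, all three being separating and not bounding disks.
\end{theorem}

\subsection{The disk-pushing subgroup}

Let $S$ be a surface of genus at least two with one boundary component $\delta$. Cap it off with a disk, and let $\pi$ be the fundamental group of the closed surface, based in this disk. The kernel $P$ of the induced map of mapping class groups is the \emph{disk-pushing subgroup}. It lies in the Torelli group $\cI(S)$ and is a central extension of $\pi$ by $\langle T_\delta\rangle$. Conjugation by $\Mod(S)$ induces the natural action on $\pi$; see \cite[\S4.2]{FM}. For $S=\Sigma_g^1$ we have $\cI_g^1/P=\cI_g$ and $\tau(P)=\Omega\wedge H$.

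\begin{lemma}\label{lemma:Capping}
Let $S=\Sigma_g^1$ and $k\geqslant3$. Then $\langle T_\delta\rangle\cap\gamma_k\cI_g^1=1$ and $P\cap\gamma_k\cI_g^1=\gamma_kP$.
\end{lemma}

\begin{proof}
The group $\gamma_k\cI_g^1$ acts trivially on $\pi_1(S)/\gamma_{k+1}\pi_1(S)$. The twist $T_\delta^n$ acts on the free group $\pi_1(S)$ as conjugation by $\delta^{\pm n}$, which is nontrivial modulo $\gamma_4$ for $n\ne0$. This gives the first claim.

An element $f\in P\cap\gamma_k\cI_g^1$ acts on $\pi$ as conjugation by its image in $\pi$, so this image is central modulo $\gamma_{k+1}\pi$. The graded Lie ring of $\pi$ has trivial center \cite{AK}, so the image lies in $\gamma_k\pi$. Thus $f\in T_\delta^n\gamma_kP$, and $n=0$ by the first claim.
\end{proof}

\subsection{Notation and structure of the paper}

When the surface is understood, we write $\cI$, $\cK$, $U$, and put
\[
D\coloneqq\cI',\qquad A\coloneqq\cI/D,\qquad M\coloneqq D^{\ab}.
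\]
Let $J\subset\Z[A]$ be the augmentation ideal. The $\Z[A]$-module $M$ is generated by the commutators of finitely many generators of $\cI$. The submodule $J^kM$ is the image of $\gamma_{k+2}\cI$; in particular, $J^2M=\gamma_4\cI/\cI''$. We proceed as follows.

\textbf{Step 1.} In Section~\ref{section:Nilpotent}, we show that every action of $\cI$ on an affine line is abelian. This gives Theorem~\ref{theorem:A}.

\textbf{Step 2.} Nilpotency reduces the upper bound in Theorem~\ref{theorem:B} to a computation in $J^2M/J^3M$, which we carry out in Sections~\ref{section:Relations}--\ref{section:General}.

\textbf{Step 3.} In Section~\ref{section:Torsion}, we map $J^2M$ onto $\Z/2$ for every $g$, and onto $\Z/3$ for $g=3$.

\noindent
Section~\ref{section:Rank} contains the computation of the ranks.

\section{\texorpdfstring{Nilpotency of $M$}{Nilpotency of M}}\label{section:Nilpotent}

Let $\Bbbk$ be a field and let $\Aff(\Bbbk)=\Bbbk\rtimes\Bbbk^\times$ be the affine group of the line. The centralizer of a nontrivial translation is the group of translations. Any element that is not a translation has a unique fixed point, and its centralizer is the stabilizer of this point. In particular, every nontrivial element has an abelian centralizer. For a homomorphism $\rho$ to $\Aff(\Bbbk)$, we denote its linear part by $\chi$.

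\begin{proposition}\label{proposition:Affine}
For $g\geqslant3$ and $b\in\{0,1\}$, every homomorphism $\rho\colon\cI_g^b\to\Aff(\Bbbk)$ has abelian image.
\end{proposition}

We need three lemmas.

\begin{lemma}\label{lemma:Dichotomy}
Let $S$ have genus $h\geqslant2$ and one boundary component, and let $\rho\colon\cI(S)\to\Aff(\Bbbk)$ be a homomorphism. Then either $\rho(P)=1$ or $\rho(\cI(S))$ is abelian.
\end{lemma}

\begin{proof}
We first show that $\rho(P)$ is abelian. Suppose it is not. Since $T_\delta$ is central, $\rho(T_\delta)=1$, so $\rho|_P$ factors through $\pi$. As in \cite[\S5]{Ps}, view the closed surface as a $4h$-gon with opposite sides glued. The $2h$ segments through its center that join midpoints of opposite sides are simple loops generating $\pi$, and any two of them cross exactly once. Some two of them, $u$ and $v$, have noncommuting images.

A neighborhood of $u\cup v$ is a once-holed torus; let $x$ be its boundary. Then $\pi=\langle u,v\rangle*_{\langle z\rangle}\Gamma$, where $z$ represents $x$ and $\Gamma$ is the fundamental group of the other side. The element $z$ lies in $\Gamma'$ and is conjugate to $[u,v]^{\pm1}$, so $\rho(z)\ne1$. The twist $T_x$ fixes $u$ and $v$, whence $\rho(T_x)=1$. It acts on $\Gamma$ as conjugation by $z^{\pm1}$. Therefore $\rho(\Gamma)$ centralizes $\rho(z)$ and is abelian. This gives $\rho(z)=1$, a contradiction.

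Now assume $\rho(P)\ne1$. If $\chi(P)\neq1$, then the abelian normal subgroup $\rho(P)$ has a unique fixed point, and all of $\rho(\cI(S))$ fixes it. Otherwise, $\rho|_P$ is a nonzero homomorphism $P^{\ab}\to\Bbbk$ with $\rho(fpf^{-1})=\chi(f)\rho(p)$. Every $f\in\cI(S)$ fixes $T_\delta$ and acts trivially on $\pi^{\ab}$, so it acts unipotently on $P^{\ab}$. Hence $\chi=1$. In both cases the image is abelian.
\end{proof}

For a once-holed torus $\Theta\subset\Sigma_g$, let $\cI_\Theta$ and $P_\Theta$ be the images in $\cI_g$ of the Torelli group and of the disk-pushing subgroup of its complement. By Lemma~\ref{lemma:Dichotomy}, every $\rho\colon\cI_g\to\Aff(\Bbbk)$ satisfies
\begin{equation}\label{eq:Commute}
[\rho(\cI_\Theta),\rho(P_\Theta)]=1.
\end{equation}

\begin{lemma}\label{lemma:Generation}
Let $\Theta\subset\Sigma_3$ be a once-holed torus. Then $A$ is generated by the images of $P_\Theta$ and of the groups $P_{\Theta'}$ with $\Theta'$ disjoint from $\Theta$.
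\end{lemma}

\begin{proof}
Choose a symplectic basis with $H_1(\Theta)=W_3$. By the formulas of Section~\ref{section:Johnson}, $\tau(P_\Theta)$ contains $\Omega_3\wedge H$ and $\sigma(P_\Theta)$ contains $\bar a_3\bar b_3B_1$. In the same way, the groups $P_{\Theta'}$ contribute $x\wedge y\wedge H$ and $\bar x\bar yB_1$ for all $x,y\in W_1+W_2$ with $x\cdot y=1$.

These elements $x\wedge y$ span $\Lambda^2(W_1+W_2)$. Take $x=a_1$ and $y=b_1+v$ with $v\in\{0,a_2,b_2,a_2+b_2\}$. We see that the span of the elements $\bar x\bar y$ contains $\bar a_1\bar b_1$, $\bar a_1\bar a_2$, $\bar a_1\bar b_2$, and $\bar a_1$. This holds for every symplectic basis of $W_1+W_2$, and $1=\bar a_1+\bar b_1+\overline{a_1+b_1}$. So the span contains all polynomials of degree at most two in $\bar a_1,\bar b_1,\bar a_2,\bar b_2$.

A monomial of degree at most three involves either both variables of index $3$ or at most one of them. Hence the subgroup $A_0\leqslant A$ in question maps onto $U$ and onto $A/2A$. The first fact shows that $A/A_0$ is a quotient of $\cK/D$, so it is killed by $2$. The second then gives $A_0=A$.
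\end{proof}

The next lemma is proved by the argument of \cite[Lemma~3.4]{Ps}.

\begin{lemma}\label{lemma:Torus}
For every basic commutator $[T_x,T_yT_z^{-1}]$ on $\Sigma_g$, there is a once-holed torus $\Theta$ disjoint from $x\cup y\cup z$. If $g=3$, then $T_yT_z^{-1}\in P_\Theta$.
\end{lemma}

\begin{proof}
Each side of $y\cup z$ has positive genus and contains two arcs of $x$. Some arc joins $y$ to $z$; let $F$ be the side containing it. Cutting $F$ along this arc gives a connected surface of the same genus with one boundary component. The second arc separates this surface because $x$ is separating. One of the two pieces has positive genus and contains the required $\Theta$. If $g=3$, then $F$ has genus one, so $y$ and $z$ become isotopic when $\Theta$ is replaced with a disk.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:Affine}]
By Lemma~\ref{lemma:Dichotomy}, the statement for $\Sigma_g$ implies the statement for $\Sigma_g^1$. We therefore take $b=0$ and use induction on $g$. We may assume $\chi\ne1$, and we must show that $\rho$ kills the generators in Theorem~\ref{theorem:BMP}.

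Let $g=3$. Basic commutators are killed by \eqref{eq:Commute} and Lemma~\ref{lemma:Torus}. A nontrivial separating curve $x$ bounds a once-holed torus $\Theta$. The twist $T_x$ lies in $\cI_\Theta$ and in $\cI_{\Theta'}$ for every $\Theta'$ disjoint from $\Theta$. If $\rho(T_x)$ were a nontrivial translation, then by \eqref{eq:Commute} the character $\chi$ would be trivial on $P_\Theta$ and on all these $P_{\Theta'}$. This contradicts Lemma~\ref{lemma:Generation}.

Since $T_x^2\in D$, we have $\chi(T_x)=\pm1$. So either $\rho(T_x)=1$, or the characteristic is not $2$ and $\rho(T_x)$ is a reflection. In both cases $\rho(T_x^2)=1$. In characteristic $2$, all separating twists are killed, and with them the generators of the third type. In other characteristics, such a generator is sent to a translation with trivial square, hence to $1$.

Let $g\geqslant4$. For each generator there is a once-holed torus $\Theta$ disjoint from the curves involved. The generator then lies in $\cI_\Theta'$. This is clear for a basic commutator, and for the other two types it follows from Theorem~\ref{theorem:BMP} for $\Sigma_{g-1}^1$. By induction, $\rho(\cI_\Theta')=1$.
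\end{proof}

The passage to nilpotency is an easy case of \cite[Theorem~1.6]{EH}; we include the argument.

\begin{proof}[Proof of Theorem~\ref{theorem:A}]
Suppose that no power of $J$ annihilates $M$. The ring $\Z[A]$ is Noetherian and Jacobson, so some maximal ideal $\mathfrak m$ contains the annihilator of $M$ but not $J$. Put $\Bbbk\coloneqq\Z[A]/\mathfrak m$. The natural character $\chi\colon A\to\Bbbk^\times$ is nontrivial, and Nakayama's lemma gives a surjection of modules $M\to\Bbbk$.

Hence $\cI$ maps onto an extension of $A$ by $\Bbbk$. Each $a\in A$ acts on $H^2(A;\Bbbk)$ both trivially and as the scalar $\chi(a)$, so this group vanishes and the extension splits. The composite $\cI\to\Bbbk\rtimes A\to\Aff(\Bbbk)$ has nonabelian image, contrary to Proposition~\ref{proposition:Affine}.

Thus $\cI/\cI''$ is nilpotent, and so is its quotient $\cI/\cK'$. Finally, subgroups of finitely generated nilpotent groups are finitely generated.
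\end{proof}

\section{Relations in the graded module}\label{section:Relations}

In Sections~\ref{section:Relations}--\ref{section:General} we invert $2$. Put $N\coloneqq M\otimes\Z[1/2]$. An element $e\in\cK/D$ satisfies $(e-1)^2=-2(e-1)$ in the group ring, so it acts trivially on $N$ by Theorem~\ref{theorem:A}. The transfer now gives
\begin{equation}\label{eq:N}
N\cong\cK^{\ab}\otimes\Z[1/2].
\end{equation}

Let $N_k\coloneqq J^kN/J^{k+1}N$; we write $N_k(\Sigma_g^b)$ to specify the surface. The sum of the $N_k$ is a graded module over the symmetric algebra of $U$, in which $\tau(f)$ acts as $f-1$. We denote this action by juxtaposition. For $k=0,1$ we have $N_k=(\gamma_{k+2}\cI/\gamma_{k+3}\cI)\otimes\Z[1/2]$. Hence the commutator defines an alternating bilinear map $c\colon U\times U\to N_0$ that satisfies the Jacobi identity
\begin{equation}\label{eq:Jacobi}
u\,c(v,w)+v\,c(w,u)+w\,c(u,v)=0.
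\end{equation}

Every nonzero unimodular $Y\subset H$ is the homology of a subsurface of $\Sigma_g^1$ bounded by one curve. By the change of coordinates principle, this curve is unique up to the action of $\cI$. Its twist therefore defines a class $t_Y\in N_0$, and these classes span $N_0$ by \eqref{eq:N}. We use the same notation for their images for the closed surface, where $t_Y=t_{Y^\perp}$.

\begin{lemma}\label{lemma:Relations}
After a possible change of the sign of $c$, the following relations hold:
\begin{gather}
u\,t_Y=0\quad\text{for } u\in\Lambda^3Y+\Lambda^3Y^\perp+\Omega_Y\wedge Y^\perp,\label{eq:R1}\\
t_{X+Y+Z}+t_X+t_Y+t_Z=t_{X+Y}+t_{X+Z}+t_{Y+Z},\label{eq:R2}\\
c(x\wedge\Omega_Y,y\wedge\Omega_Y)=t_{Y+W}+t_Y-t_W.\label{eq:R3}
\end{gather}
Here $X,Y,Z$ are pairwise orthogonal nonzero unimodular subgroups, and $W=\langle x,y\rangle$ is a plane orthogonal to $Y$ with $x\cdot y=1$.
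\end{lemma}

\begin{proof}
The elements $u$ in \eqref{eq:R1} are Johnson images of mapping classes supported away from the curve. Relation \eqref{eq:R2} is the lantern relation.

For \eqref{eq:R3}, take disjoint curves $d$ and $d'$ corresponding to $Y$ and $Y+W$. They bound a two-holed torus $F$. Push the hole $d$ along two simple loops in $F$ that cross once and represent $x$ and $y$. This gives BP maps $\alpha$ and $\beta$ with Johnson images $x\wedge\Omega_Y$ and $y\wedge\Omega_Y$, up to a common sign. The commutator of the loops is a simple loop surrounding $d'$. Therefore
\[
[\alpha,\beta]=(T_{d'}T_{d''}^{-1})^{\varepsilon}\,T_d^n,
\]
where $d''\subset F$ bounds a once-holed torus with homology $W$, and the sign $\varepsilon$ depends only on conventions. Capping off $d'$ with a disk kills $\alpha$ and $T_{d'}$ and makes $d''$ isotopic to $d$. Hence $n=\varepsilon$, and we replace $c$ with $\varepsilon c$.
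\end{proof}

We apply these relations to two kinds of pushing subgroups:
\begin{enumerate}
\item[(i)] $V=W^\perp$ and $\hat x=x\wedge\Omega_W$ for $x\in V$, where $W$ is a plane;
\item[(ii)] $V=H$ and $\hat x=x\wedge\Omega$ for $x\in V$, where $b=1$.
\end{enumerate}
Let $Z_W$ in case (i), and $Z_\partial$ in case (ii), be the span in $N_2$ of the elements $\hat x\,\hat y\,c(\hat z,\hat z')$ with $x,y,z,z'\in V$.

\begin{lemma}\label{lemma:Pushing}
We have $Z_\partial=0$ for $g\geqslant3$ and $Z_W=0$ for $g\geqslant4$. For the closed surface $\Sigma_3$, we have $3Z_W=0$.
\end{lemma}

\begin{proof}
For a unimodular $Y\subset V$ of rank $2m\in\{2,4\}$, put $c_Y\coloneqq\sum c(\hat a_i,\hat b_i)$, where the sum is over a symplectic basis of $Y$. Relations \eqref{eq:R2} and \eqref{eq:R3} give, in cases (i) and (ii) respectively,
\[
c_Y=t_{Y+W}+(2m-1)t_W-t_Y,\qquad c_Y=t_{Y^\perp}+(2m-1)t_H-t_Y.
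\]
Let $x\in Y$ and $y\in V\cap Y^\perp$. By \eqref{eq:R1}, $\hat x$ kills the first two terms and $\hat y$ kills the last one. Thus
\begin{equation}\label{eq:Mixed}
\hat x\,\hat y\,c_Y=0.
\end{equation}

Fix any symplectic basis of $V$ and put $c_i\coloneqq c(\hat a_i,\hat b_i)$. Apply \eqref{eq:Mixed} with $Y=\langle a_1,b_1\pm a_2\rangle$, $x=a_1$, $y=b_2\pm a_1$, and subtract the two results. We get $\hat a_1\hat b_2\,c(\hat a_1,\hat a_2)=-\hat a_1^2c_1$. Replacing $(a_2,b_2)$ with $(b_2,-a_2)$ gives $\hat a_1\hat a_2\,c(\hat b_2,\hat a_1)=-\hat a_1^2c_1$. Multiplying the Jacobi identity for $\hat a_1,\hat a_2,\hat b_2$ by $\hat a_1$, we obtain
\begin{equation}\label{eq:Two}
\hat a_1^2c_2=2\hat a_1^2c_1.
\end{equation}
The classes $c_Y$ of planes span all the $c(\hat z,\hat z')$, and squares of primitive vectors span a symmetric square over $\Z[1/2]$. In view of \eqref{eq:Mixed}, the module $Z_W$ or $Z_\partial$ is therefore spanned by $\hat a_1^2c_1$ and $\hat a_1^2c_2$, taken over all symplectic bases of $V$.

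Suppose that $V$ has rank at least six. Applying \eqref{eq:Mixed} to $W_1+W_2$ and to $W_1$ gives $\hat a_1\hat a_3c_2=0$. The same holds for the basis in which $b_1$ and $a_3$ are replaced with $b_1-b_3$ and $a_1+a_3$. Hence $\hat a_1^2c_2=0$, and $\hat a_1^2c_1=0$ by \eqref{eq:Two}.

For $\Sigma_3$ in case (i), the class $c_1+c_2=2t_W$ is killed by $\hat a_1$. Together with \eqref{eq:Two}, this gives $3\hat a_1^2c_1=3\hat a_1^2c_2=0$.
\end{proof}

\section{The closed surface of genus three}\label{section:GenusThree}

In this section the surface is $\Sigma_3$. Our aim is the following statement.

\begin{proposition}\label{proposition:GenusThree}
The module $N_2(\Sigma_3)$ is the sum of the submodules $Z_W$ over all planes $W$.
\end{proposition}

We often use the equality $a_3\wedge\Omega_2=-a_3\wedge\Omega_1$ in $U$ and its analogues. For $\eta,\eta'\in\Lambda^2H$, put
\[
q(\eta)\coloneqq\sum_{i=1}^3c(\eta\wedge a_i,\eta\wedge b_i),\qquad q(\eta,\eta')\coloneqq q(\eta+\eta')-q(\eta)-q(\eta').
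\]
The quadratic map $q$ does not depend on the symplectic basis. By \eqref{eq:R3}, $q(\Omega_W)=2t_W$ for every plane $W$. Hence, by \eqref{eq:R1}, the expression
\[
\Phi(x,y,h)\coloneqq(x\wedge y\wedge h)\,q(x\wedge y)\in N_1
\]
vanishes whenever $x\cdot y=1$. Since $3$ is not inverted, removing this condition takes some care.

\begin{lemma}\label{lemma:Polynomial}
As a polynomial in the coordinates of $x,y,h$ with coefficients in $N_1$, the expression $\Phi$ is zero.
\end{lemma}

\begin{proof}
A homogeneous cubic with coefficients in a $\Z[1/2]$-module is zero if it vanishes at all integer points: evaluate it at $e_i$, $e_i\pm e_j$, and $e_i+e_j+e_k$. So it suffices to prove that $\Phi(x,y,h)=0$ for all $x,y,h\in H$. We may assume $x=a_3$.

Put $V\coloneqq W_1+W_2$. For $y\in V$ and fixed $h$, write
\[
\Phi(a_3,nb_3+y,h)=n^3\Phi_0+n^2\Phi_1(y)+n\Phi_2(y)+\Phi_3(y),
\]
where $\Phi_i$ is homogeneous of degree $i$. This vanishes for $n=1$. Evaluating at $0$ and $\pm y$, we find that $\Phi_0=\Phi_2(y)=0$ and $\Phi_3(y)=-\Phi_1(y)$. Thus $\ell(y,h)\coloneqq\Phi(a_3,y,h)$ is bilinear on $V\times H$, and it remains to prove that $\ell=0$.

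We may take $y=a_1$ and let $h$ be a basis vector. The cases $h=a_1,a_3$ are trivial. The symplectic basis is arbitrary, and $\Phi$ is skew-symmetric in its first two arguments. So the cases $h=b_2,b_3$ reduce to the cases $h=a_2,b_1$, respectively.

Let $h=a_2$ and put $u\coloneqq a_3\wedge a_1\wedge a_2$. Since $\ell$ is alternating on $V$, we have $u\,q(a_3\wedge y)=\ell(a_1,a_2)$ for each of the vectors $y=a_1$, $a_2$, $a_1\pm a_2$. The parallelogram law for $q$ gives $2\ell(a_1,a_2)=4\ell(a_1,a_2)$, so $\ell(a_1,a_2)=0$.

Let $h=b_1$. Put $v_0\coloneqq a_3\wedge a_1\wedge b_1$, $v_1\coloneqq a_3\wedge a_1\wedge a_2$, and $v_2\coloneqq a_3\wedge a_1\wedge b_2$. From the definition of $q$,
\begin{gather*}
q(a_3\wedge a_1)=c(v_1,v_2),\\
q(a_3\wedge a_1,a_3\wedge a_2)=2c(v_0,v_1),\qquad q(a_3\wedge a_1,a_3\wedge b_2)=2c(v_0,v_2).
\end{gather*}
In particular, $m\coloneqq\ell(a_1,b_1)$ equals $v_0\,c(v_1,v_2)$. For $y,z\in V$, the equality $\ell(a_1+y,z)-\ell(a_1-y,z)=2\ell(y,z)$ expands to
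\[
(a_3\wedge a_1\wedge z)\,q(a_3\wedge a_1,a_3\wedge y)+(a_3\wedge y\wedge z)\,q(a_3\wedge a_1)=0.
\]
For $(y,z)=(a_2,b_2)$ and $(b_2,a_2)$, this reads $2v_2\,c(v_0,v_1)=m$ and $2v_1\,c(v_2,v_0)=m$. The Jacobi identity now gives $2m=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:GenusThree}]
We compute modulo the sum of all the $Z_W$. It suffices to show that $uu't_{W_3}=0$ for all $u,u'\in U$ and every symplectic basis. Put $V\coloneqq W_1+W_2$. By \eqref{eq:R1}, we need only consider the bilinear maps
\[
B_{w,w'}(\xi,\xi')\coloneqq(w\wedge\xi)(w'\wedge\xi')\,t_{W_3},\qquad w,w'\in W_3,
\]
on $\Lambda^2V/\langle\Omega_V\rangle=\langle\Omega_1\rangle\oplus(W_1\otimes W_2)$.

We first show that these maps are alternating. Put $\phi(\xi)\coloneqq B_{w,w'}(\xi,\xi)$. By \eqref{eq:R3},
\[
t_{W_3}=t_{W_1}+t_{W_2}-c(a_3\wedge\Omega_1,b_3\wedge\Omega_1),
\]
and $w\wedge\Omega_1$ kills $t_{W_1}$ and $t_{W_2}$. So $\phi(\Omega_1)=0$, and likewise $\phi(\Omega_Y)=0$ for every plane $Y\subset V$. For a primitive $x\in W_1$ and any $y\in W_2$, the elements $\Omega_1\pm x\wedge y$ have the form $\Omega_Y$. It follows that $\phi$ factors through $W_1\otimes W_2$ and vanishes on tensors of rank one. It is thus a multiple of the determinant. The element $(a_1+a_2)\wedge(2b_1-b_2)$ also has the form $\Omega_Y$, and its component in $W_1\otimes W_2$ has determinant $\pm2$. Hence $\phi=0$.

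The maps $B_{w,w}$ are also symmetric, so they vanish. It remains to treat $B\coloneqq B_{a_3,b_3}$. Write $\hat h\coloneqq h\wedge\Omega_3$. For $x,y\in V$ and variables $s_1,s_2$, put $\eta\coloneqq(a_3+s_1x)\wedge(b_3+s_2y)$. The coefficient of $s_1s_2$ in $q(\eta)$ is
\[
q_{x,y}\coloneqq q(\Omega_3,x\wedge y)+q(x\wedge b_3,a_3\wedge y).
\]
For $h\in V$, Lemma~\ref{lemma:Polynomial} gives $\hat h^2q(\eta)=\bigl(h\wedge(\eta-\Omega_3)\bigr)^2q(\eta)$. Comparing the coefficients of $s_1s_2$, we obtain
\begin{equation}\label{eq:Second}
\hat h^2q_{x,y}=2(h\wedge x\wedge b_3)(h\wedge a_3\wedge y)\,q(\Omega_3)=4B(h\wedge x,h\wedge y).
\end{equation}
Put $r\coloneqq c(\hat a_1,\hat a_2)$. The definition of $q$ gives $q(\Omega_3,a_1\wedge a_2)=2r$ and
\[
q(a_1\wedge b_3,a_3\wedge a_2)=r+c(a_1\wedge a_2\wedge b_3,a_3\wedge\Omega_1)+c(a_1\wedge a_2\wedge a_3,b_3\wedge\Omega_1).
\]
Exchanging the indices $1$ and $2$ changes the sign of $r$ and preserves the last two terms. Thus $q_{a_1,a_2}-q_{a_2,a_1}=6r$. Since $\hat h^2r\in Z_{W_3}$, relation \eqref{eq:Second} yields $8B(h\wedge a_1,h\wedge a_2)=0$.

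For $h=b_1$, this says that $B(\Omega_1,b_1\wedge a_2)=0$. Varying the bases of $W_1$ and $W_2$, we see that $B(\Omega_1,\xi)=0$ for all $\xi$. The same holds with any plane $Y\subset V$ in place of $W_1$, and the elements $\Omega_Y$ span $\Lambda^2V$. Hence $B=0$.
\end{proof}

\section{One boundary component and higher genus}\label{section:General}

An element of $\gamma_4\cI_g^1$ whose image lies in $\cI_g''$ belongs to $(\cI_g^1)''(P\cap\gamma_4\cI_g^1)$. Lemma~\ref{lemma:Capping} therefore gives an exact sequence
\begin{equation}\label{eq:Exact}
\gamma_4P\longrightarrow\gamma_4\cI_g^1/(\cI_g^1)''\longrightarrow\gamma_4\cI_g/\cI_g''\longrightarrow0.
\end{equation}
Since $\gamma_5\cI_g^1$ maps onto $\gamma_5\cI_g$, the kernel of the surjection $N_2(\Sigma_g^1)\to N_2(\Sigma_g)$ is spanned by the image of $\gamma_4P$. This span is $Z_\partial$, so Lemma~\ref{lemma:Pushing} gives
\begin{equation}\label{eq:Iso}
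N_2(\Sigma_g^1)\cong N_2(\Sigma_g).
\end{equation}

\begin{proposition}\label{proposition:Upper}
We have $3N_2(\Sigma_3^b)=0$, and $N_2(\Sigma_g^b)=0$ for $g\geqslant4$.
\end{proposition}

\begin{proof}
The first claim follows from Proposition~\ref{proposition:GenusThree}, Lemma~\ref{lemma:Pushing}, and \eqref{eq:Iso}. We also see that $N_2(\Sigma_3^1)$ is the sum of its submodules $Z_W$.

Let $g\geqslant4$ and $b=1$. An embedding $\Sigma_3^1\subset\Sigma_g^1$ sends each $Z_W$ into the corresponding submodule for $\Sigma_g^1$, which is zero. Hence, for every unimodular $X\subset H$ of rank six,
\begin{equation}\label{eq:Local}
uu't_Y=0\quad\text{if } Y\subset X\text{ and } u,u'\in\Lambda^3X.
\end{equation}
By \eqref{eq:R2}, it suffices to prove that $uu't_Y=0$ for all $u,u'\in U$ when $Y$ has rank two or four.

Let $Y$ be a plane. By \eqref{eq:R1}, we may take $u=w\wedge\Omega_W$ and $u'=w'\wedge\xi$, where $w,w'\in Y$, $W\subset Y^\perp$ is a plane, and $\xi\in\Lambda^2Y^\perp$. The group $\Lambda^2Y^\perp$ is spanned by the subgroups $\Lambda^2(W+W')$ for planes $W'$ orthogonal to $Y+W$. So \eqref{eq:Local} applies.

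This case, together with \eqref{eq:R1} and \eqref{eq:R2}, shows that for every symplectic basis
\begin{equation}\label{eq:Switch}
u'(w\wedge\Omega_3)\,t_{W_1+W_2}=-u'(w\wedge\Omega_3)\,t_{W_1+W_3},\qquad w\in W_2,\ u'\in U.
\end{equation}

Now let $Y$ have rank four. By \eqref{eq:R1}, we may assume that each of $u,u'$ has the form $h\wedge\Omega_W$, with $h$ primitive and $W$ a plane, and is of one of two types:
\[
\text{(I)}\ \ h\in Y^\perp,\ W\subset Y;\qquad\qquad\text{(II)}\ \ h\in Y,\ W\subset Y^\perp.
\]
Changing $Y$ by means of \eqref{eq:Switch} and then expanding $u'$ again, we reduce to the case where $u=h\wedge\Omega_W$ has type (I).

Suppose that $u'=h'\wedge\Omega_{W'}$ has type (I). By linearity we may assume $h\cdot h'=1$, and then \eqref{eq:Local} applies.

Suppose that $u'$ has type (II). Choose a symplectic basis with $Y=W_1+W_2$, $W\in\{W_1,W_2\}$, and $u'=w\wedge\Omega_3$. By linearity and symmetry, we may assume $w\in W_2$. Since $h\wedge\Omega_Y$ kills $t_Y$, we may also assume $u=h\wedge\Omega_2$. Finally, by linearity, we may assume that $h$ either lies in $W_3$ or is orthogonal to $W_3$. In the first case \eqref{eq:Local} applies. In the second, $uu't_Y=-u'u\,t_{W_1+W_3}=0$ by \eqref{eq:Switch} and \eqref{eq:R1}.
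\end{proof}

Let $R=\Z[1/6]$ for $g=3$ and $R=\Z[1/2]$ for $g\geqslant4$. Proposition~\ref{proposition:Upper} says that $J^2M\otimes R=J^3M\otimes R$. By Theorem~\ref{theorem:A}, this module is zero and $J^2M$ is finitely generated. So $J^2M$ is finite, and its order has no prime divisors other than those listed in Theorem~\ref{theorem:B}.

\section{\texorpdfstring{Elements of order $2$ and $3$ in $J^2M$}{Elements of order 2 and 3}}\label{section:Torsion}

Let $\cL=\bigoplus\cL_k$ be the free Lie ring on $H$. The higher Johnson homomorphisms \cite{Mo} send $\gamma_k\cI_g^1$ to derivations of $\cL$ that raise degree by $k$ and kill $\Omega=\sum[a_i,b_i]$, and they take commutators to brackets. In degree one, $u=x\wedge y\wedge z$ corresponds, up to a sign convention, to the derivation
\[
E_u\colon h\longmapsto(x\cdot h)[y,z]+(y\cdot h)[z,x]+(z\cdot h)[x,y].
\]
Let $\fd=\bigoplus\fd_k$ be the Lie ring generated by all the $E_u$, and let $\fp\subset\fd$ be the subring generated by the $E_{\Omega\wedge h}$. Then $\fd_k$ and $\fp_k$ are the images of $\gamma_k\cI_g^1$ and $\gamma_kP$. By \eqref{eq:Exact}, for both values of $b$ the group $J^2M$ maps onto
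\[
\Delta_g\coloneqq\fd_4/\bigl([\fd_2,\fd_2]+\fp_4\bigr).
\]
The three lemmas of this section therefore complete the proof of Theorem~\ref{theorem:B}.

We give each $a_i$ \emph{weight} $1$ and each $b_i$ weight $-1$; this defines a second grading on $\fd$ and $\fp$. Let $\cL^+\subset\cL$ be the subring generated by $a_1,\ldots,a_g$.

\begin{lemma}\label{lemma:Three}
The group $\Delta_3$ maps onto $\Z/3$.
\end{lemma}

\begin{proof}
Define a Lie homomorphism $\epsilon\colon\cL\to\mathfrak{pgl}_3(\F_3)$ by sending all the $b_i$ to zero and $a_1,a_2,a_3$ to the matrix units $e_{12},e_{23},e_{31}$. Modulo scalar matrices, $e\coloneqq e_{11}-e_{22}=e_{22}-e_{33}=e_{33}-e_{11}$. For $x,y,z\in\cL_1^+$, we have
\begin{equation}\label{eq:Det}
\epsilon[x,[y,z]]=\det(x,y,z)\,e,\qquad[e,\epsilon x]=-\epsilon x,\qquad[e,\epsilon[y,z]]=\epsilon[y,z].
\end{equation}
For $E\in\fd_4$, put $\lambda(E)\coloneqq\epsilon(Eb_1)$. This depends only on the component of $E$ of weight $6$, so $\lambda(\fp_4)=0$.

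The weight-$6$ part of $[\fd_2,\fd_2]$ is spanned by brackets $[F,E]$ with $F$ of weight $2$ and $E$ of weight $4$. Here $Ea_i=0$, while $Eb_i$ and $Fa_i$ lie in $\cL_3^+$. Write $\epsilon(Eb_i)=n_ie$. Applying $\epsilon$ to $E\Omega=\sum[a_i,Eb_i]=0$ gives $\sum n_i\epsilon a_i=0$. Hence all the $n_i$ vanish, and $\epsilon\circ E=0$.

For $x\in\cL_1^+$, write $\epsilon(Fx)=\varphi(x)e$. By \eqref{eq:Det},
\[
\epsilon F[x,[y,z]]=\varphi(x)\,\epsilon[y,z]+\varphi(y)\,\epsilon[z,x]+\varphi(z)\,\epsilon[x,y].
\]
This is alternating in $x,y,z$, so it is $\det(x,y,z)$ times a fixed element. Thus $\epsilon\circ F$ vanishes on $\cL_3^+\cap\Ker\epsilon$, and in particular on $Eb_1$. We conclude that $\lambda([F,E])=0$.

It remains to see that $\lambda\ne0$. The square of a twist about a curve corresponding to $W_1$ lies in $\gamma_2\cI_3^1$. Its Johnson image is $\pm2T$, where $Th=[\Omega_1,h]$ for $h\in W_1$ and $Th=0$ for $h\in W_1^\perp$. The derivation $E_0\coloneqq E_{a_1\wedge a_2\wedge a_3}$ kills $\cL^+$ and sends $b_1$ to $\xi\coloneqq[a_2,a_3]$. Since $T\xi=0$,
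\[
[E_0,[E_0,T]]\,b_1=E_0^2[[a_1,b_1],b_1]=2[[a_1,\xi],\xi].
\]
The image of this element under $\epsilon$ is $2e_{21}\ne0$.
\end{proof}

The next lemma uses an infinitesimal form of the Magnus representation.

\begin{lemma}\label{lemma:TwoLow}
The group $\Delta_3$ maps onto $\Z/2$. Moreover, $\fd_3/\fp_3$ is infinite for $g=3$.
\end{lemma}

\begin{proof}
Put $\theta(h)\coloneqq a_3\cdot h$, and make $H$ a Lie ring with the bracket $\theta(x)y-\theta(y)x$. Let $\epsilon\colon\cL\to H$ be the Lie homomorphism that extends the identity. For $E\in\fd$, the map $\bar E\coloneqq\epsilon E|_H$ takes values in $\Ker\theta$. Every such linear map is a derivation of our bracket. Hence $\epsilon E=\bar E\epsilon$, and $E\mapsto\bar E$ is a Lie homomorphism. Since $\epsilon\Omega=-a_3$, we have $\bar Ea_3=0$. So $\fd$ acts on $\Ker\theta/\langle a_3\rangle=W_1\oplus W_2$.

For $u=b_3\wedge x\wedge y$ with $x,y\in W_1+W_2$, the derivation $E_u$ acts by $h\mapsto(y\cdot h)x-(x\cdot h)y$. All other basis monomials act by zero. Thus $\fp_1$ acts by scalars, so $\fp_3$ and $\fp_4$ act by zero. The elements of $\fd_1$ act by block matrices
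\[
\begin{pmatrix}m&X\\X^*&n\end{pmatrix},
\]
where $m,n$ are scalars and $X^*$ is the adjugate of the $2\times2$ matrix $X$. The commutator of two such matrices has upper right block
\begin{equation}\label{eq:Block}
(m_1-n_1)X_2-(m_2-n_2)X_1.
\end{equation}
Modulo $2$, this commutator again has the displayed form, with both diagonal blocks equal to the scalar $\det(X_1+X_2)-\det X_1-\det X_2$. Applying \eqref{eq:Block} once more, we see that the upper right block vanishes modulo $2$ on $[\fd_2,\fd_2]$.

On the other hand, let $E\coloneqq E_{b_3\wedge\Omega_1}$ and $F\coloneqq E_{b_3\wedge a_1\wedge a_2}$. Then $-E$ acts as the projection onto $W_1$. So for every $k$, the upper right block of $(\ad E)^kF$ equals that of $F$ up to sign, and it is nonzero modulo $2$. Taking $k=3$ and $k=2$ proves the two claims.
\end{proof}

For $g\geqslant4$, we use a noncyclic form of the traces of Morita \cite{Mo} and of Enomoto and Satoh \cite{ES}.

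\begin{lemma}\label{lemma:TwoHigh}
For $g\geqslant4$, the group $\Delta_g$ maps onto $\Z/2$.
\end{lemma}

\begin{proof}
Embed $\cL$ in the tensor algebra of $H$, and let $w\mapsto\bar w$ denote reversal of words. Recall that $\bar w=(-1)^{k-1}w$ for $w\in\cL_k$. For $E\in\fd$, write $Ex=\sum_yE^{x,y}y$, where $x,y$ run over the symplectic basis, and put $\tr E\coloneqq\sum_xE^{x,x}$. The Leibniz rule gives
\[
\tr[E,F]=E(\tr F)-F(\tr E)+\sum_{x,y}[F^{x,y},E^{y,x}].
\]
It follows first that $\tr\fd_2\subset\cL_2$, and then that $\tr[\fd_2,\fd_2]\subset\cL_4+[H^{\otimes2},H^{\otimes2}]$.

Call a word \emph{odd} if it is an odd permutation of $a_1a_2a_3a_4$. Define $\odd,\psi\colon H^{\otimes4}\to\F_2$ as follows: $\odd$ is the sum of the coefficients of all odd words, and $\psi$ is the sum over the odd words with $a_1$ in the first or third position. Exchanging the two halves of a word and reversing it are both even permutations. Hence $\psi$ kills $[H^{\otimes2},H^{\otimes2}]$, and $\psi(w-\bar w)=\odd(w)$.

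The element $[x_1,[x_2,[x_3,x_4]]]$ equals $w-\bar w$ for $w=x_1[x_2,[x_3,x_4]]$. Here $w$ is a signed sum of two even and two odd permutations of $x_1x_2x_3x_4$. So $\psi$ and $\odd$ vanish on $\cL_4$, and $\odd$ also vanishes on cyclic rotations of elements of $\cL_4$. In particular, $\psi\circ\tr$ kills $[\fd_2,\fd_2]$.

The map $\psi\circ\tr$ depends only on the component of weight $4$. Let $E\in\fd_4$ have weight $4$, so that $Ea_i\in\cL_5^+$. The words of $E\Omega=0$ that end in $b_i$ give $Ea_i=-\sum_ja_jE^{b_j,b_i}$. Since $Ea_i$ is invariant under reversal, $E^{b_i,b_i}=-\overline{E^{a_i,a_i}}$. Therefore $\psi(\tr E)=\sum_i\odd(E^{a_i,a_i})$.

Suppose further that $Ea_i=[z_i,a_i]$ with $z_i\in\cL_4^+$. Define $\partial_i$ by $z=\sum_i(\partial_iz)a_i$. Then $E^{a_i,a_i}=z_i-a_i\partial_iz_i$, and so
\begin{equation}\label{eq:Trace}
\psi(\tr E)=\sum_i\odd(a_i\,\partial_iz_i).
\end{equation}
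The derivations $E_{\Omega\wedge a_j}$ restrict to inner derivations of $\cL^+$. Thus, for $E\in\fp_4$ of weight $4$, we can take all the $z_i$ equal to one element $z$. Then $\sum a_i\partial_iz$ is a cyclic rotation of $z$, and \eqref{eq:Trace} vanishes. Hence $\psi\circ\tr$ factors through $\Delta_g$.

For $i\ne j$, the derivation $K_{ij}\coloneqq-E_{\Omega_i\wedge a_j}$ sends $a_i$ to $[a_j,a_i]$ and kills the other $a_k$. The element $E\coloneqq[K_{21},[K_{13},[K_{14},K_{12}]]]$ has the form above, with
\[
z_1=[a_3,[a_4,[a_1,a_2]]],\qquad z_2=[a_1,[a_3,[a_4,a_2]]],\qquad z_i=0\ \text{ for } i\geqslant3.
\]
Here $a_1\partial_1z_1=-a_1a_3a_4a_2$ and $a_2\partial_2z_2=a_2a_1a_3a_4$. Only the second word is odd, so $\psi(\tr E)=1$.
\end{proof}

\section{The rank in genus three}\label{section:Rank}

\begin{proof}[Proof of Theorem~\ref{theorem:C}]
By Theorem~\ref{theorem:B}, the subgroup $J^2M$ contains elements of order $2$ and $3$, and the rank of $M$ is the sum of the ranks of $N_0$ and $N_1$.

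Let $b=0$, and extend scalars to $\CC$. Write $V_\lambda$ for the irreducible representation of $\mathfrak{sp}_6$ with highest weight $\lambda=(\lambda_1,\lambda_2,\lambda_3)$; thus $U=V_{111}$. By Hain \cite[\S10]{H}, the commutator identifies $N_0$ with $\Lambda^2U=V_{220}\oplus\CC$, which has dimension $91$. Since $\Sp_6(\Z)$ is Zariski dense, $N_1$ is a quotient of the $\mathfrak{sp}_6$-module $U\otimes\Lambda^2U$. It is nonzero by Lemmas~\ref{lemma:Capping} and~\ref{lemma:TwoLow}.

The weights of $U$ are $(\pm1,\pm1,\pm1)$ and the permutations of $(\pm1,0,0)$, all of multiplicity one. Hence the constituents of $U\otimes V_{220}$ occur at most once and are among
\[
V_{331},\quad V_{320},\quad V_{311},\quad V_{221},\quad V_{210},\quad V_{111}.
\]
The Casimir operator $C$ acts on $V_\lambda$ as $\sum\lambda_i(\lambda_i+8-2i)$. This gives $51$, $39$, $35$, $31$, $21$, $15$ on these six modules, and $28$ on $V_{220}$.

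Fix a plane $W$. As a module over $\mathfrak k\coloneqq\mathfrak{sp}(W)\oplus\mathfrak{sp}(W^\perp)$, the space $U$ is the sum of the irreducible modules $U'\coloneqq\Omega_W\wedge W^\perp$ and $U''\coloneqq W\wedge\Lambda^2W^\perp$. By \eqref{eq:R1}, $U't_W=0$.

We claim that $U$ does not occur in $N_1$. It occurs at most twice in $U\otimes\Lambda^2U$, so every equivariant map from this module to $U$ has the form
\[
u\otimes(v\wedge w)\longmapsto\alpha\langle v,w\rangle u+\beta\bigl(\langle u,v\rangle w-\langle u,w\rangle v\bigr).
\]
Here $\langle\ ,\ \rangle$ is the invariant symplectic form on $U$, which is nondegenerate on $U'$. If the map factors through $N_1$, then \eqref{eq:Jacobi} gives $\alpha+2\beta=0$, and $U'q(\Omega_W)=0$ gives $2\alpha-\beta=0$. So the map is zero, which proves the claim. In particular, $U$ kills the trivial summand of $N_0$.

Let $X_i$ be an orthonormal basis of $\mathfrak k^\perp\subset\mathfrak{sp}_6$ for the form that defines $C$, and let $u\in U''$. Since $\mathfrak k$ kills $t_W$,
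\[
C(ut_W)=(15+28)\,ut_W+2\sum_i(X_iu)(X_it_W).
\]
The operators $X_i$ exchange $W$ and $W^\perp$, so $X_iu\in U'$ and $(X_iu)t_W=0$. Applying $X_i$ to this equality gives $(X_iu)(X_it_W)=-(X_i^2u)t_W$. The Casimir operator of $\mathfrak k$ acts on $U''$ as $3+8$, so $\sum X_i^2u=4u$. Hence $C(ut_W)=35\,ut_W$. These elements span $N_1$, so $N_1=V_{311}$, which has dimension $216$. The rank of $M$ is $91+216=307$.

Now let $b=1$. By Lemma~\ref{lemma:Capping}, the kernel of $\cI_3^1/\gamma_4\cI_3^1\to\cI_3/\gamma_4\cI_3$ is $P/\gamma_4P$, an extension of $\pi/\gamma_4\pi$ by $\Z$. The first three lower central quotients of $\pi$ have ranks $6$, $14$, and $64$; see \cite{L}. The first of these accounts for the difference between the ranks of $U_3^1$ and $U_3$. So the rank of $M$ is $307+1+14+64=386$.
\end{proof}

\begin{thebibliography}{BMP}

\bibitem[AK]{AK} M.~Asada and M.~Kaneko, \emph{On the automorphism group of some pro-$l$ fundamental groups}, Adv. Stud. Pure Math. \textbf{12} (1987), 137--159.

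\bibitem[BMP]{BMP} T.~E.~Brendle, D.~Margalit, and A.~Putman, \emph{The kernel of the Birman--Craggs--Johnson homomorphism}, arXiv:2608.26001.

\bibitem[CEP]{CEP} T.~Church, M.~Ershov, and A.~Putman, \emph{On finite generation of the Johnson filtrations}, J. Eur. Math. Soc. \textbf{24} (2022), 2875--2914.

\bibitem[DHP]{DHP} A.~Dimca, R.~Hain, and S.~Papadima, \emph{The abelianization of the Johnson kernel}, J. Eur. Math. Soc. \textbf{16} (2014), 805--822.

\bibitem[ES]{ES} N.~Enomoto and T.~Satoh, \emph{New series in the Johnson cokernels of the mapping class groups of surfaces}, Algebr. Geom. Topol. \textbf{14} (2014), 627--669.

\bibitem[EH]{EH} M.~Ershov and S.~He, \emph{On finiteness properties of the Johnson filtrations}, Duke Math. J. \textbf{167} (2018), 1713--1759.

\bibitem[FaM]{FaM} Q.~Faes and G.~Massuyeau, \emph{On the non-triviality of the torsion subgroup of the abelianized Johnson kernel}, arXiv:2209.12740.

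\bibitem[FM]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[G]{G} A.~A.~Gaifullin, \emph{Finite generation of abelianizations of the genus $3$ Johnson kernel and the commutator subgroup of the Torelli group for $\mathrm{Out}(F_3)$}, arXiv:2507.20710.

\bibitem[H]{H} R.~Hain, \emph{Infinitesimal presentations of the Torelli groups}, J. Amer. Math. Soc. \textbf{10} (1997), 597--651.

\bibitem[J0]{J0} D.~Johnson, \emph{An abelian quotient of the mapping class group $\mathcal I_g$}, Math. Ann. \textbf{249} (1980), 225--242.

\bibitem[JQ]{JQ} D.~Johnson, \emph{Quadratic forms and the Birman--Craggs homomorphisms}, Trans. Amer. Math. Soc. \textbf{261} (1980), 235--254.

\bibitem[J1]{J1} D.~Johnson, \emph{The structure of the Torelli group I}, Ann. of Math. (2) \textbf{118} (1983), 423--442.

\bibitem[J2]{J2} D.~Johnson, \emph{The structure of the Torelli group II}, Topology \textbf{24} (1985), 113--126.

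\bibitem[J3]{J3} D.~Johnson, \emph{The structure of the Torelli group III}, Topology \textbf{24} (1985), 127--144.

\bibitem[L]{L} J.~P.~Labute, \emph{On the descending central series of groups with a single defining relation}, J. Algebra \textbf{14} (1970), 16--23.

\bibitem[Mo]{Mo} S.~Morita, \emph{Abelian quotients of subgroups of the mapping class group of surfaces}, Duke Math. J. \textbf{70} (1993), 699--726.

\bibitem[MSS]{MSS} S.~Morita, T.~Sakasai, and M.~Suzuki, \emph{Torelli group, Johnson kernel, and invariants of homology spheres}, Quantum Topol. \textbf{11} (2020), 379--410.

\bibitem[NSS]{NSS} Y.~Nozaki, M.~Sato, and M.~Suzuki, \emph{Abelian quotients of the $Y$-filtration on the homology cylinders via the LMO functor}, Geom. Topol. \textbf{26} (2022), 221--282.

\bibitem[Ps]{Ps} N.~Pshenichnyi, \emph{The commutator subgroup of the Torelli group of a genus-three surface has finitely generated abelianization}, arXiv:2611.24813.

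\end{thebibliography}

\end{document}
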